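\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}{Definition}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}
\title{Thin and Thick Orbits in Multivalued Maps and the Local Dimensions of Bernoulli Convolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Bernoulli convolution with parameter $\beta\in(1,2)$ is governed by a map of the unit interval which is two-valued on an overlap region. The branches of the orbit of a point are its addresses, or $\beta$-expansions. For special algebraic $\beta$ there are network-like orbits with many different growth factors. We prove that for almost every $\beta$ there are only two kinds of orbits, with no exceptional point. Either a point has countably many addresses and its orbit grows at most polynomially, or its orbit grows with factor $2/\beta$, is equidistributed, and the addresses form a set of dimension $1-\log\beta/\log 2$.

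This determines the multifractal structure of typical Bernoulli convolutions. The local dimension exists at every point and takes only the values $1$ and $\log2/\log\beta$. The $L^q$-spectrum, for all real $q$, consists of two linear pieces. The main step is an entropy argument in the parameter: an orbit which contains a binary tree of a certain fixed depth must grow exponentially forever.
\end{abstract}

\section{Introduction}
Let $1<\beta<2$ and $t=1/\beta$. The contractions $f_0(x)=tx$ and $f_1(x)=tx+1-t$ of $I=[0,1]$ have the inverses
\[ g_0(x)=\beta x\ \mbox{ on } [0,t],\qquad g_1(x)=\beta x+1-\beta\ \mbox{ on } [1-t,1]. \]
Together these form a multivalued map, with two values on the overlap region $D=[1-t,t]$. The Bernoulli convolution $\nu$ is the probability measure with $\nu=\frac12f_0\nu+\frac12f_1\nu$. For a word $w=w_0\dots w_{n-1}$ of zeros and ones let $f_w=f_{w_0}\circ\dots\circ f_{w_{n-1}}$, $g_w=f_w^{-1}$ and $I_w=f_w(I)$. The points $g_w(x)$ with $x\in I_w$ are the successors of $x$, and
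\[ N_n(x)=\#\{w\in\{0,1\}^n \mid x\in I_w\} \]
counts generation $n$ of the orbit. An infinite branch of the orbit is an address of $x$. The limit of $N_n(x)^{1/n}$, if it exists, is the growth factor of $x$. It determines the local dimension of $\nu$ at $x$.

Bandt \cite{Ba} related the zeros and peaks of Bernoulli convolutions to special orbits, and raised the questions of the growth factor and the asymptotic distribution of a general orbit. He concentrated on parameters $t$ below $t_2=\frac12(\sqrt5-1)$, where the set $A_t$ of points with a unique address is infinite. Its Hausdorff dimension, which we call $a(t)$, vanishes for $t\ge t_{KL}\approx0.5595$ and tends to 1 for $t\to\frac12$, see \cite{GS,KKL}. There are also points with any finite or a countable number of addresses, for suitable parameters \cite{Si9}. All these have growth factor 1, while the mean of $N_n$ is $(2/\beta)^n$. Bandt's finite networks give further values, such as $\sqrt[3]2$ for $t=t_2$ and $\sqrt[6]2$ for a Perron number $\beta\approx1.7924$. We show that for almost every parameter no further value occurs at any point.

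\begin{Theorem}[Two kinds of orbits]\label{main}\hfill\\
There is a set $E\subset(\frac12,1)$ of Lebesgue measure zero such that for each $t\notin E$ there are an integer $d$ and a closed set $Z\subset I$ of dimension $a(t)<1$ with the following properties.
\begin{enumerate}
\item[(i)] Every $x\in Z$ has at most countably many addresses, and $N_n(x)\le2(n+1)^d$ for all $n$.
\item[(ii)] Every $x\in I\setminus Z$ has growth factor $2/\beta$. Its addresses form a set of Hausdorff dimension $1-\log\beta/\log2$ in $\{0,1\}^{\mathbb N}$, where cylinders of length $n$ have diameter $2^{-n}$.
\item[(iii)] Let $x\in I\setminus Z$, and let $x_0,\dots,x_n$ be chosen uniformly among the $N_n(x)$ paths of length $n$ in its orbit. Then $\frac1n\sum_{k<n}\delta_{x_k}$ converges weakly to $\nu$, in probability.
\end{enumerate}
Moreover, for every $t_0$ and $\alpha>a(t_0)$ there is a neighborhood $J$ of $t_0$ with $\dim_H(E\cap J)\le\alpha$. In particular, $E\cap[t_{KL},1)$ has dimension zero.
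\end{Theorem}

We call the points of $Z$ \emph{thin} and the others \emph{thick}. The local dimension of $\nu$ at $x$ is the limit of $\log\nu[x-r,x+r]/\log r$ for $r\to0$. The $L^q$-spectrum is
\[ \tau(q)=\lim_{r\to0}\frac{\log\sup\sum_i\nu[x_i-r,x_i+r]^q}{\log r}, \]
where the supremum runs over families of disjoint intervals with centers in $I$.

\begin{Theorem}[Multifractal structure of typical Bernoulli convolutions]\label{multi}\hfill\\
Let $t\notin E$. The local dimension of $\nu$ exists at every point of $I$. It equals $\log2/\log\beta$ at thin points and $1$ at thick points. The limit $\tau(q)$ exists for every real $q$, and
\[ \tau(q)=\min\Big\{\,q-1\ ,\ q\,\frac{\log2}{\log\beta}-a(t)\Big\}. \]
\end{Theorem}

So the multifractal spectrum consists of two points. The Legendre transform of $\tau$ is the segment joining them, and the multifractal formalism fails on the whole interior of this segment.

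\smallskip
{\bf Earlier work.} Solomyak \cite{So} proved that $\nu$ is absolutely continuous for almost every $t$. Shmerkin reduced the exceptional set to dimension zero \cite{Sh14}, and showed that outside such a set the lower local dimension is at least 1 at every point \cite{Sh19}. This gives the upper bound $2/\beta$ for the growth, and $\tau(q)$ for $q\ge0$; see also \cite{BF}. Recently the exact overlaps conjecture was proved \cite{KK1,OA1}, singular non-Pisot parameters were found \cite{OA2,CFMZ}, and continuous densities were obtained for explicit $\beta$ near 1 \cite{KK2}. These results do not bound the mass of an interval from below.

Lower bounds for the growth are known for almost every point \cite{Si3,FS,Ke}. For $t>t_2$ every $x\in(0,1)$ has a continuum of addresses \cite{EJK}, and $N_n(x)$ grows at some positive exponential rate \cite{FS,Bak}. For $t<t_2$, Jordan, Shmerkin and Solomyak \cite{JSS} identified $A_t$ as a set of maximal local dimension. To our knowledge it was open whether, for typical $t<t_2$, other local dimensions above 1 occur, and whether uncountably many addresses force exponential growth. The difficulty in this range is that an orbit might branch for a long time and then fall, with all its branches, into $A_t$.

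\smallskip
{\bf The method.} Suppose two addresses of a point separate at time $j$. The distance of the two successors at time $k$ then depends on the digit of $t$ at position $k-j$. But a short block of an address has bounded entropy, so it can depend on only a few digits of $t$. In a deep binary tree of addresses we find a pair for which neither block depends on the digit in question. If the addresses rarely branch, it follows that $t$ can be read off from one of them. They have too little entropy for that, unless $t$ lies in a set of dimension about $a(t)$.

Counting parameters digit by digit goes back to Erd\H os and Kahane, see \cite{PSS}, and the choice of the pair resembles Tao's entropy decrement argument \cite{Ta}. In the passage from exponential to maximal growth we use a recurrent compact set, in the spirit of Moreira and Yoccoz \cite{MY}. We also apply Shmerkin's theorem with auxiliary weights on long blocks, an idea of Jordan and Rapaport \cite{JR}.

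Sections 2 and 3 contain elementary facts on orbits and on addresses which rarely branch. The entropy argument is in Section 4. Theorem \ref{main} is proved in Section 5 and Theorem \ref{multi} in Section 6, where we also say what remains open.

\section{Addresses, forks and local dimension}
For a finite or infinite word $w$ let $\pi_t(w)=(1-t)\sum_{k\ge0}w_kt^k$, and let $\sigma$ be the shift. A sequence $w$ is an address of $x$ exactly if $\pi_t(w)=x$. The successor on this branch at time $k$ is $x_k=\pi_t(\sigma^kw)$. The points 0 and 1 have only themselves as successors. Every point has a successor, so $N_n(x)$ is nondecreasing in $n$.

\begin{Proposition}[Growth and local mass]\label{mass}\hfill\\
For each $t$ there is a constant $C$ such that for all $x\in I$ and all $n$
\[ 2^{-n}N_n(x)\le\nu[x-t^n,x+t^n]\le C(n+1)2^{-n}N_n(x). \]
\end{Proposition}

{\it Proof.} We have $\nu=2^{-n}\sum_{|w|=n}f_w\nu$, which gives the first inequality. For the second we count the words $w$ of length $n$ with ${\rm dist}(x,I_w)\le t^n$. Extend $g_0,g_1$ linearly to $\mathbb R$ and follow $x$ along $w$. The final position is within distance 1 of $I$. Suppose the position leaves $I$ at time $k+1$, say to the left. It then stays negative, and a further digit 1 puts it below $1-\beta$. This can happen only in the last $O(1)$ steps. So $w$ is determined by its first $k+1$ digits up to a bounded number of choices. The count is at most $C\sum_{k\le n}N_k(x)$. \hfill$\Box$

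\begin{Definition}[Branching times and forks]\hfill\\
A time $k$ is a branching time of the sequence $w$, for the parameter $t$, if $\pi_t(\sigma^kw)\in D$.

A fork of depth $0$ is a single word. A fork of depth $d$ is a set $F$ of $2^d$ words of equal length such that, if $p$ is their longest common prefix, the words of $F$ beginning with $p0$ and those beginning with $p1$ form two forks of depth $d-1$. A point $x$ has the fork $F$ if $x$ is an interior point of $I_u$ for all $u\in F$.
\end{Definition}

The set of points which have a fork of depth $d$ is open. We note one more fact, which follows by induction on $b$:
\begin{equation}\label{tree}
\begin{array}{l}\mbox{if $x\in I_u$, and every address of $x$ beginning with $u$ has}\\ \mbox{at least $b$ branching times in $[\,|u|,n)$, then $N_n(x)\ge2^b$.}\end{array}
\end{equation}

\begin{Proposition}[Orbits without a deep fork]\label{nofork}\hfill\\
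If $x$ has no fork of depth $d\ge1$, then $x$ has at most countably many addresses, and $N_n(x)\le2(n+1)^d$.
\end{Proposition}

{\it Proof.} Consider a set of words of length $k$ which contains no fork of depth $d$, and split it according to the first letter. At most one of the two parts contains a fork of depth $d-1$. By induction the set has at most $\sum_{i<d}\binom ki\le(k+1)^{d-1}$ elements. This bounds the number of paths of length $k$ from $x$ which avoid 0 and 1. Once a path has reached 0 or 1 it continues uniquely. Summing over $k\le n$ gives the estimate.

If the closed set of addresses is uncountable, it contains a perfect set. Each prefix $u$ of an element of this set has several extensions, so $g_u(x)\ne0,1$. These prefixes contain forks of every depth. \hfill$\Box$

\section{Addresses which rarely branch}
Let $S_t$ be the set of sequences $w$ such that for all $k$
\begin{equation}\label{gap}
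\pi_t(\sigma^kw)\le1-t\ \mbox{ if } w_k=0,\qquad \pi_t(\sigma^kw)\ge t\ \mbox{ if } w_k=1.
\end{equation}
This is a subshift. Let $h(t)$ be its topological entropy. At a time $k$ which is not a branching time, any sequence fulfils \eqref{gap} with strict inequality. So the unique addresses are the sequences for which \eqref{gap} is always strict. Part (i) below is essentially known, cf.\ \cite{GS,KKL}.

\begin{Proposition}[Entropy of addresses with few branching times]\label{rare}\hfill
\begin{enumerate}
\item[(i)] For all $t\in(\frac12,1)$ we have $a(t)=h(t)/\log\beta<1$.
\item[(ii)] For $t_0\in(\frac12,1)$ and $\varepsilon>0$ there are a neighborhood $J$ of $t_0$ and $\eta_0>0$ with the following property. For large $n$, there are at most $e^{(h(t_0)+\varepsilon)n}$ prefixes of length $n$ of sequences which, for some $t\in J$, have at most $\eta_0n$ branching times below $n$.
\end{enumerate}
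\end{Proposition}

{\it Proof.} (i): If $w,w'\in S_t$ first differ at position $k$, then
\begin{equation}\label{bilip}
(2t-1)t^k\le|\pi_t(w)-\pi_t(w')|\le t^k.
\end{equation}
Thus $X=\pi_t(S_t)$ is homeomorphic to $S_t$, and $\dim_HX=h(t)/\log\beta$ by \cite[Proposition III.1]{Fu}. Since $\pi_t$ is injective on $S_t$, only countably many sequences of $S_t$ have equality somewhere in \eqref{gap}. Hence $a(t)=\dim_HX$.

Suppose $h(t)\ge\log\beta$. Then $S_t$ has at least $\beta^k$ words of each length $k$, and \eqref{bilip} shows that $X$ has positive Lebesgue measure. Let $\pi_t(w)$ be a density point. The points of $X$ within distance $(2t-1)t^k$ of it share the prefix $w_0\dots w_{k-1}$, so $g_{w_0\dots w_{k-1}}$ maps them into $X$. We obtain intervals of fixed length in which the relative measure of $X$ tends to 1. The closed set $X$ then contains an interval, which is impossible.

(ii): Choose $\ell$ so that $S_{t_0}$ has at most $e^{(h(t_0)+\varepsilon/2)\ell}$ words of length $\ell$. By compactness there are $L\ge\ell$ and $J$ such that a sequence without branching times in $[0,L)$, for some $t\in J$, begins with one of these words. Otherwise a limit of counterexamples would fulfil \eqref{gap} for $t_0$. Now cut a prefix of length $n$ into blocks of length $\ell$. All but at most $(\eta_0n+1)L$ blocks are words of $S_{t_0}$. For small $\eta_0$ and large $n$, the positions and contents of the other blocks allow at most $e^{\varepsilon n/2}$ choices. \hfill$\Box$

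\section{Deep forks force exponential growth}
We use the transversality lemma of Solomyak, in the form of \cite{PS}. There is $\delta>0$ such that every power series $P$ with coefficients in $\{-1,0,1\}$ and $P(0)=\pm1$ satisfies
\begin{equation}\label{trans}
|P(s)|<\delta\ \Longrightarrow\ |P'(s)|>\delta\qquad\mbox{ for } 0\le s\le2^{-2/3}.
\end{equation}
Note that $t_2<0.625<2^{-2/3}$. Shannon entropy $H$ and mutual information $I(\cdot\,;\cdot)$ are taken with natural logarithms.

\begin{Theorem}[Growth after a fork of fixed depth]\label{fork}\hfill\\
Let $\frac12<t_0\le t_2$ and $\alpha>a(t_0)$. There are a neighborhood $J$ of $t_0$, an integer $d$, a number $\eta>0$ and a set $E_J$ with $\dim_HE_J\le\alpha$ such that the following holds for $t\in J\setminus E_J$. If $x$ has a fork of depth $d$, then $N_n(x)\ge2^{\eta n/2}$ for all sufficiently large $n$.
\end{Theorem}

{\it Proof.} Let $h=h(t_0)$. Choose $\varepsilon>0$ and a compact interval $J\subset(\frac12,0.625]$ around $t_0$ so that Proposition \ref{rare}(ii) holds and
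\begin{equation}\label{alpha}
h+3\varepsilon<\alpha\log(1/\max J).
\end{equation}
Constants $c,C>0$ depend only on $J$. We shall choose integers $k_0$, $R$, $T\ge k_0$ and $d_0$, in this order, and then $\eta\le\eta_0$. We put $d=d_0T$.

In a fork $F$ of depth $d_0$, each word $u$ passes through $d_0$ splittings, at positions $j_1(u)<\dots<j_{d_0}(u)$. Call $F$ \emph{spread} if consecutive positions always differ by at least $T$. A fork of depth $d$ contains a spread fork of depth $d_0$: use only every $T$-th splitting, and follow one arbitrary side at the others.

Fix a spread fork $F$. Let $\Theta_n$ be the set of $t\in J$ for which some point has addresses $w^u$, $u\in F$, such that $w^u$ begins with $u$ and has at most $\eta n$ branching times below $n$. We shall prove:
\begin{equation}\label{cover}
\begin{array}{l}\mbox{for large $n$, the set $\Theta_n$ is covered by $ne^{(h+3\varepsilon)n}$ intervals}\\ \mbox{of length at most $(\max J)^n$.}\end{array}
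\end{equation}
By \eqref{alpha}, $\limsup\Theta_n$ then has dimension at most $\alpha$. Let $E_J$ be the union of these sets over the countably many $F$. If $t\notin E_J$, $x$ has the fork $F$ and $n$ is large, there is $u\in F$ such that all addresses of $x$ beginning with $u$ have more than $\eta n$ branching times below $n$. The theorem follows from \eqref{tree}.

\smallskip
{\bf Step 1. A random parameter.} Cut $J$ into $n$ equal intervals, fix one of them, $J'$, and take $\rho\in J'$. For $s\in J'$ and $k\le2n$, the ratio $s^k/\rho^k$ lies between two absolute constants. Let $\cP_m$ be the partition of $J'$ by the dyadic intervals of the largest length not exceeding $\rho^m$. These partitions are nested.

In each cell of $\cP_n$ which meets $\Theta_n$ select one parameter of $\Theta_n$, together with its addresses $w^u$. For every $u$, record the branching times of $w^u$ below $n$ and the digits of $w^u$ at these times. If $\eta$ is small in terms of $d_0$, the number of possible records is at most
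\[ \Big(\sum_{i\le\eta n}\binom ni2^i\Big)^{2^{d_0}}\le e^{\varepsilon n}. \]
Let $\Theta$ be a largest set of selected parameters with the same record. For \eqref{cover} it suffices to show $\log|\Theta|\le(h+2\varepsilon)n$.

From now on $t$ is uniformly distributed on $\Theta$. Let $\theta_m$ be the cell of $\cP_m$ which contains $t$, and put
\[ W^u_k=w^u_0\dots w^u_{k-1},\qquad Y^u_k=w^u_k\dots w^u_{k+T-1},\qquad x^u_k=\pi_t(\sigma^kw^u). \]
All these are functions of $t$. We have $H(\theta_n)=\log|\Theta|$, and $H(W^u_n)\le(h+\varepsilon)n$ by Proposition \ref{rare}(ii). So we need one $u\in F$ with
\begin{equation}\label{goal}
H(\theta_n\mid W^u_n)\le\varepsilon n.
\end{equation}
Below, $k$ runs from $k_1$ to $n-k_0$. Here $k_1$ exceeds the length of the words of $F$ by a large constant, which depends only on $J$.

\smallskip
{\bf Step 2. One address determines the other.} Let $u,v\in F$ first differ at position $j$, and let $m=k-j+k_0$. We claim that, for a suitable $k_0$ depending only on $J$,
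\begin{equation}\label{det}
W^v_k\ \mbox{ is a function of }\ (W^u_{k+k_0},\theta_m).
\end{equation}
Take two parameters $t,\tilde t\in\Theta$ with the same $W^u_{k+k_0}$ and $\theta_m$, and mark the objects of $\tilde t$ with a tilde. The functions $s\mapsto\pi_s(w)$ and $s\mapsto s^i$ are uniformly Lipschitz on $J$. Since $x^v_j=x^u_j$, and the digits of $w^u$ and $\tilde w^u$ agree on $[j,j+m)$, we get $|x^v_j-\tilde x^v_j|\le C\rho^m$.

Suppose $w^v$ and $\tilde w^v$ first differ at position $i<k$. Then $i>j$. The records agree, so $i$ is a branching time for neither sequence. By \eqref{gap}, $|x^v_i-\tilde x^v_i|\ge t+\tilde t-1\ge c$. Writing $x^v_j=\pi_t(w^v_j\dots w^v_{i-1})+t^{i-j}x^v_i$, and likewise for $\tilde t$, we find
\[ |x^v_j-\tilde x^v_j|\ge c\rho^{i-j}-C\rho^m\ge(c\rho^{-k_0}-C)\rho^m. \]
For large $k_0$ the two estimates contradict each other. This proves \eqref{det}.

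\smallskip
{\bf Step 3. Choice of a pair.} Put
\[ I^u_k(j)=H(Y^u_k\mid W^u_k,\theta_{k-j+k_0})-H(Y^u_k\mid W^u_k,\theta_{k-j+T}). \]
The function $m\mapsto H(Y^u_k\mid W^u_k,\theta_m)$ is nonincreasing, with values in $[0,T]$. Since $F$ is spread, the intervals $[k-j_i(u)+k_0,\,k-j_i(u)+T]$ do not overlap. Hence
\[ \sum_{i=1}^{d_0}I^u_k(j_i(u))\le T\qquad\mbox{ for all $u$ and $k$.} \]
Choose $u\in F$ and $i\in\{1,\dots,d_0\}$ uniformly and independently. Let $v\in F$ take the other side at the $i$-th splitting, and the same side as $u$ at all other levels. Then $v$ is also uniform and independent of $i$, and $u,v$ first differ at $j=j_i(u)=j_i(v)$. Taking the mean, we find a pair with
\begin{equation}\label{pair}
\sum_k\big(I^u_k(j)+I^v_k(j)\big)\le 2Tn/d_0.
\end{equation}
We fix this pair.

\smallskip
{\bf Step 4. The next digits of the parameter are predictable.} Fix $k$, and put
\[ m=k-j+k_0,\qquad \cG=(W^u_k,W^v_k,\theta_m),\qquad \theta=\theta_{k-j+T}. \]
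By \eqref{det} and $T\ge k_0$, the word $W^v_k$ is a function of $(Y^u_k,W^u_k,\theta_m)$. The chain rule gives
\[ I(Y^u_k;\theta\mid\cG)\le I(Y^u_k,W^v_k;\theta\mid W^u_k,\theta_m)=I^u_k(j). \]
The same holds with $u$ and $v$ exchanged. Let $\xi=\pi_\rho(Y^u_k)-\pi_\rho(Y^v_k)$. Both terms lie in $[0,1]$, so Pinsker's inequality yields
\begin{equation}\label{pinsker}
\EE\,\big|\EE[\xi\mid\cG,\theta]-\EE[\xi\mid\cG]\big|\le\sqrt{I^u_k(j)}+\sqrt{I^v_k(j)}.
\end{equation}
Since $|t-\rho|\le1/n$, we have $|\xi-(x^u_k-x^v_k)|\le C\rho^T$ for large $n$.

On the other hand, $w^u$ and $w^v$ are addresses of the same point. Therefore $x^u_k-x^v_k=\psi(t)$, where
\[ \psi(s)=(1-s)s^{j-k}P(s),\qquad P(s)=\sum_{i=j}^{k-1}(w^v_i-w^u_i)s^{i-j}. \]
The polynomial $P$ is determined by $\cG$, and $P(0)=\pm1$. From $|\psi(t)|\le1$ we get $|P(t)|\le C\rho^{k-j}$, and then $|P|\le C\rho^{k-j}$ on the whole cell $\theta_m$. We have
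\[ \psi'(s)=s^{j-k}\Big((1-s)P'(s)-\Big(1+\frac{(k-j)(1-s)}s\Big)P(s)\Big). \]
By the choice of $k_1$, the number $(k-j)\rho^{k-j}$ is small. So \eqref{trans} implies
\begin{equation}\label{slope}
c\rho^{j-k}\le|\psi'|\le C\rho^{j-k}\qquad\mbox{ on }\theta_m.
\end{equation}
In particular $\psi$ varies by at most $C\rho^T$ on $\theta$, and $|\EE[\xi\mid\cG,\theta]-\psi(t)|\le C\rho^T$. With \eqref{pinsker} we obtain
\[ \EE\,\big|\psi(t)-\EE[\xi\mid\cG]\big|\le e_k:=C\rho^T+\sqrt{I^u_k(j)}+\sqrt{I^v_k(j)}. \]

Thus $|\psi(t)-\EE[\xi\mid\cG]|\le\rho^R$ outside an event of probability at most $2^Re_k$. By \eqref{slope}, this inequality confines $t$ to an interval of length $C\rho^{k-j+R}$ determined by $\cG$. Such an interval meets at most $C$ cells of $\cP_{m+R}$. In any case $\theta_m$ contains at most $2^{R+1}$ of these cells. It follows that
\begin{equation}\label{predict}
H(\theta_{m+R}\mid\cG)\le C+(R+1)2^Re_k.
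\end{equation}

\smallskip
{\bf Step 5. Summation.} Let $H_m=H(\theta_m\mid W^u_n)$, which is nondecreasing in $m$. By \eqref{det}, $\cG$ is a function of $(W^u_n,\theta_m)$. So $H_{m+R}-H_m$ is bounded by \eqref{predict}. The sum of these differences over $k$ is at least $R\,H_n-O(1)$, where $O(1)$ may depend on $F$ and $R$ but not on $n$. By \eqref{pair} and the Cauchy--Schwarz inequality,
\[ \sum_ke_k\le n\big(C\cdot0.625^T+2\sqrt{T/d_0}\,\big). \]
Therefore
\[ H_n\le n\Big(\frac CR+2^{R+1}\big(C\cdot0.625^T+2\sqrt{T/d_0}\,\big)\Big)+O(1). \]
Choose $R$ large, then $T$, then $d_0$, so that the factor of $n$ is less than $\varepsilon$. This gives \eqref{goal} for large $n$, and with it \eqref{cover}. \hfill$\Box$

\medskip
We say that $t$ has a \emph{growth gap} if there are an open set $U\subset(0,1)$, an integer $d$ and $\eta>0$ such that
\begin{itemize}
\item each $x\in Z=I\setminus U$ has at most countably many addresses, and $N_n(x)\le2(n+1)^d$;
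\item each $x\in U$ satisfies $\liminf\frac1n\log N_n(x)\ge\eta$.
\end{itemize}
By Proposition \ref{nofork}, the parameters $t\in J\setminus E_J$ of Theorem \ref{fork} have a growth gap, where $U$ is the set of points with a fork of depth $d$. Every $t>t_2$ has a growth gap with $U=(0,1)$. Indeed, Feng and Sidorov \cite{FS} give a positive lower bound for the $\liminf$ which is the same for all $x\in(0,1)$.

\section{Exponential growth is maximal growth}
We need three known results.
\begin{enumerate}
\item[(a)] Outside a set of $t$ of Hausdorff dimension zero, the system $\{f_0,f_1\}$ is exponentially separated: there is $c>0$ such that, for infinitely many $n$, distinct words of length $n$ satisfy $|f_w(0)-f_{w'}(0)|\ge c^n$ (Hochman \cite{Ho}).
\item[(b)] Outside a set of $t$ of Hausdorff dimension zero, $\nu$ is absolutely continuous \cite{Sh14}. It is then equivalent to Lebesgue measure on $I$ \cite{MS}.
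\item[(c)] Let $\mu$ be the self-similar measure of an exponentially separated system of maps $x\mapsto\lambda x+b_i$ with positive weights $p_i$. For every $\omega<\min\{1,\log\max p_i/\log\lambda\}$ there is $C$ with $\mu[x-r,x+r]\le Cr^\omega$ for all $x$ and $r\le1$ (Shmerkin \cite[Theorem 6.2]{Sh19}).
\end{enumerate}
Let $E$ be the set of $t$ which are exceptional in (a) or (b), or have no growth gap. By Section 4, $E$ satisfies the dimension bound in Theorem \ref{main}. Since $a(t)<1$, it is a countable union of sets of dimension less than 1, and so has measure zero.

For the rest of the paper we fix $t\notin E$ and write $\gamma=\log(2/\beta)$. From (c) and Proposition \ref{mass} we get, for every $\varepsilon>0$,
\begin{equation}\label{upper}
N_n(x)\le C_\varepsilon e^{(\gamma+\varepsilon)n}\qquad\mbox{ for all $x$ and $n$.}
\end{equation}
A countable closed set of addresses has an isolated point. So each $x\in Z$ has a successor in $A_t$, and
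\[ A_t\subset Z\subset\bigcup_wf_w(A_t). \]
Thus $\dim_HZ=a(t)<1$, and $U$ has full measure. We also have $f_w(U)\subset U$, because exponential growth passes from a successor to its ancestor.

\begin{Proposition}[Weighted count of paths]\label{weights}\hfill\\
Let $T$ be so large that $2^{-T}\le t^T/2$ and $t^T<\frac12$. Let $q$ be a nonnegative function on $\{0,1\}^T$ with $\sum q<1$ and $\max q\le t^T/2$. There is $C$ such that for all $x$ and $k$
\[ \sum_{x\in I_{u_1\dots u_k}}q(u_1)\cdots q(u_k)\le C\,2^kt^{kT}, \]
where $u_1,\dots,u_k$ run through $\{0,1\}^T$.
\end{Proposition}

{\it Proof.} The system $\{f_u\mid|u|=T\}$ is exponentially separated, since separation at length $n$ implies separation at length $T\lfloor n/T\rfloor$. The weights $p=q+(1-\sum q)2^{-T}$ form a positive probability vector with $\max p\le t^T$. Let $\mu$ be their self-similar measure. The sum is at most $\mu[x-t^{kT},x+t^{kT}]$. Apply (c) with $\omega=1-\log2/(T\log\beta)$. \hfill$\Box$

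\medskip
Let $N_n(x,K)$ be the number of words $w$ of length $n$ with $x\in f_w(K)$. It counts the successors in generation $n$ which lie in $K$.

\begin{Proposition}[A recurrent compact set]\label{recur}\hfill\\
There is a compact set $K_1\subset U$ with two properties.
\begin{enumerate}
\item[(i)] $N_n(x,K_1)\to\infty$, uniformly on compact subsets of $U$.
\item[(ii)] For each $\varepsilon>0$, the Lebesgue measure of $\{x\in I\mid N_n(x,K_1)<e^{(\gamma-\varepsilon)n}\}$ tends to zero.
\end{enumerate}
\end{Proposition}

{\it Proof.} (i): Choose $L$ with $2(L+1)^d<e^{\eta L/2}$. The function $N_L$ is upper semicontinuous, so $\{N_L\ge e^{\eta L/2}\}$ is a compact subset of $U$. Let $O$ be an open neighborhood of this set with $\overline O\subset U$.

Every $x\in U$ satisfies $N_n(x,O)\ge2$ for some $n$. Otherwise $N_{n+L}(x)\le e^{\eta L/2}N_n(x)+2^L$ for all $n$, contrary to the growth gap. The condition $N_n(x,O)\ge2$ is open in $x$, so $n$ can be bounded on every compact subset of $U$. Let $n_0$ be a bound for $\overline O$, and put
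\[ K_1=\bigcup_{|w|\le n_0}f_w(\overline O). \]
Starting in $\overline O$, we can split into two branches which return to $O$ within $n_0$ steps, and repeat this indefinitely. All points on these branches lie in $K_1$. Hence $N_n(x,K_1)\ge2^{\lfloor n/n_0\rfloor}$ on $\overline O$. The points of a compact subset of $U$ reach $O$ in bounded time, which proves (i).

(ii): The operator $\mathcal L\varphi=\frac\beta2\sum_i1_{I_i}\,\varphi\circ g_i$ is positive, preserves integrals, and fixes the density $\phi$ of $\nu$. Given $\zeta>0$, choose a compact set $K'\subset U$ and a number $M$ such that
\[ \nu(K'\cap\{\phi\le M\})>1-\zeta,\qquad \nu\{\phi<1/M\}<\zeta. \]
Let $\phi_1$ be the restriction of $\phi$ to $K'\cap\{\phi\le M\}$. Then $\mathcal L^n\phi_1\le\phi$ and $\int(\phi-\mathcal L^n\phi_1)<\zeta$. So outside a set of $\nu$-measure at most $3\zeta$,
\[ \frac1{2M}\le\frac{\phi(x)}2\le\mathcal L^n\phi_1(x)\le Me^{-\gamma n}N_n(x,K'). \]
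By (i) there is $n_1$ with $N_{n+n_1}(x,K_1)\ge N_n(x,K')$ for all $x$ and $n$. Thus the set in (ii) has $\nu$-measure tending to zero. By (b) the same holds for Lebesgue measure. \hfill$\Box$

\begin{Proposition}[Growth of thick orbits]\label{thick}\hfill\\
For each compact set $K'\subset U$ and $\varepsilon>0$ there is $c>0$ such that $N_n(x)\ge ce^{(\gamma-\varepsilon)n}$ for all $x\in K'$ and all $n$. The addresses of each $x\in U$ form a set of Hausdorff dimension at least $\gamma/\log2$.
\end{Proposition}

{\it Proof.} Let $0<\varepsilon<\gamma$. Choose $\kappa\in(0,1)$ so that the closed $\kappa$-neighborhood $K$ of $K_1$ lies in $U$, and put $\Lambda=(16/\kappa)^{1/\varepsilon}$. For large $T$, cut $I$ into cells of equal length $s\in[\kappa t^T/2,\kappa t^T]$. We only use the cells $Q$ which meet $K$. Let
\[ \cW(Q)=\{u\in\{0,1\}^T\mid Q\subset f_u(K)\}. \]
For each $y\in Q$ we have $|\cW(Q)|\ge N_T(y,K_1)$. Call $Q$ \emph{bad} if $|\cW(Q)|<e^{(\gamma-\varepsilon)T}$. By Proposition \ref{recur} we can fix $T$ so large that $|\cW(Q)|\ge\Lambda$ for all cells, the bad cells have total length less than $1/\Lambda$, and Proposition \ref{weights} applies.

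Give each bad cell the mass $m(Q)=\Lambda s/2$, and each other cell the mass $m(Q)=s/2$. Define
\[ q(u)=\sum_{Q:\ u\in\cW(Q)}\frac{m(Q)}{|\cW(Q)|}. \]
Then $\sum q=\sum m(Q)<1$. Each term is at most $s/2$, and $I_u$ contains at most $t^T/s$ cells. So $\max q\le t^T/2$.

For $x\in K$ we construct a random address. Put $y_0=x$. Given $y_i\in K$, let $Q_i$ be the leftmost cell containing $y_i$, choose $u_{i+1}$ uniformly in $\cW(Q_i)$, and put $y_{i+1}=g_{u_{i+1}}(y_i)\in K$. A path $u_1\dots u_k$ has probability $\prod_{i<k}|\cW(Q_i)|^{-1}$, and $q(u_{i+1})\ge m(Q_i)/|\cW(Q_i)|$. Proposition \ref{weights} gives
\[ \EE\prod_{i<k}m(Q_i)\le C\,2^kt^{kT}. \]
Let $b_k$ be the number of bad cells among $Q_0,\dots,Q_{k-1}$. Since $s/2\ge\kappa t^T/4$, we obtain $\EE\,\Lambda^{b_k}\le C(8/\kappa)^k$. Hence the event $b_k\ge\varepsilon k$ has probability at most $C2^{-k}$, where $C$ does not depend on $x$.

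A path with $b_k<\varepsilon k$ has probability at most $e^{-\gamma'kT}$, where $\gamma'=(1-\varepsilon)(\gamma-\varepsilon)$. Therefore
\[ N_{kT}(x)\ge(1-C2^{-k})\,e^{\gamma'kT}\qquad\mbox{ for } x\in K. \]
Almost surely $b_k<\varepsilon k$ for all large $k$. By the mass distribution principle, the addresses of $x$ have dimension at least $\gamma'/\log2$. Every point of $K'$ has a successor in $K$ at a fixed time, by Proposition \ref{recur}(i). Since $\varepsilon$ was arbitrary, both assertions follow. \hfill$\Box$

\medskip
{\it Proof of Theorem \ref{main}.} The statements on $E$ and $Z$, and part (i), are already proved. Part (ii) follows from \eqref{upper} and Proposition \ref{thick}.

For (iii), let $\varphi$ be continuous on $I$ and $\varepsilon>0$. Call $u\in\{0,1\}^T$ atypical if $\frac1T\sum_{i<T}\varphi(\pi_t(\sigma^iu))$ differs from $\int\varphi\,d\nu$ by more than $\varepsilon$. By the ergodic theorem for the Bernoulli shift, the proportion of atypical words tends to zero with $T$. Put $\Lambda=8^{1/\varepsilon}$, and let $q(u)=\Lambda2^{-T-1}$ for atypical $u$ and $q(u)=2^{-T-1}$ otherwise. For large $T$, Proposition \ref{weights} shows that at most
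\[ C\,4^k\Lambda^{-\varepsilon k}e^{\gamma kT}=C\,2^{-k}e^{\gamma kT} \]
paths of length $kT$ from $x$ contain $\varepsilon k$ or more atypical blocks. By (ii), the extensions of these paths form a vanishing proportion of all paths of length $n$, where $k=\lfloor n/T\rfloor$. On every other path, the mean of $\varphi$ differs from $\int\varphi\,d\nu$ by at most $\varepsilon+2\varepsilon\|\varphi\|_\infty$, plus an error from the ends of the blocks. By uniform continuity this error is small when $T$ and $k$ are large. \hfill$\Box$

\section{The multifractal spectrum}
{\it Proof of Theorem \ref{multi}.} By Proposition \ref{mass}, a point with growth factor $\lambda$ has local dimension $\log(2/\lambda)/\log\beta$. So the first assertion follows from Theorem \ref{main}.

For $q\ge0$, the bound (c) for $\nu$ and H\"older's inequality give $\tau(q)=q-1$, and this is the smaller of the two expressions. Now let $q<0$ and $t^{n+1}<r\le t^n$, and write $a=a(t)$. We show that the supremum in the definition of $\tau(q)$ equals
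\begin{equation}\label{sup}
e^{o(n)}\max\{\beta^{(1-q)n},\ \beta^{an}2^{-qn}\}.
\end{equation}

There are at least $c\beta^n$ disjoint intervals, with total mass at most 1. By convexity, their sum of $q$-th powers is at least $c\beta^{(1-q)n}$. By \eqref{bilip} there are also $c\beta^{an}$ disjoint intervals with centers in $\pi_t(S_t)$. The address in $S_t$ of such a center $x$ meets $D$ only in its endpoints, where the other successor is 0 or 1. Thus $N_n(x)\le n+1$, and the interval has mass at most $C(n+1)^22^{-n}$. This proves the lower bound in \eqref{sup}.

For the upper bound fix $\varepsilon>0$, and take $\eta_0$ from Proposition \ref{rare}(ii). Choose $L$ with $2(L+1)^d<2^{\eta_0L/2}$. Then $K'=\{N_L\ge2^{\eta_0L/2}\}$ is a compact subset of $U$. For a center $x$, let $m$ be the first time at which $x$ has a successor in $K'$, or $m=n$ if there is none before time $n$. Propositions \ref{mass} and \ref{thick} give
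\[ \nu[x-r,x+r]\ge c\,2^{-n}e^{(\gamma-\varepsilon)(n-m)}\ge c\,e^{-\varepsilon n}\,2^{-m}\beta^{m-n}. \]
Before time $m$ all successors lie outside $K'$, so $N_m(x)\le2^{L+\eta_0m/2}$. By \eqref{tree}, some address of $x$ has at most $L+\eta_0m/2$ branching times below $m$. Proposition \ref{rare} shows that $x$ lies in one of at most $Ce^{\varepsilon m}\beta^{am}$ intervals of length $t^m$. Each of them contains at most $C\beta^{n-m}$ centers. So the sum of $q$-th powers is at most
\[ Ce^{(1+|q|)\varepsilon n}\sum_{m=0}^n\big(\beta^a2^{-q}\big)^m\big(\beta^{1-q}\big)^{n-m}. \]
The largest term belongs to $m=0$ or $m=n$. Since $\varepsilon$ was arbitrary, \eqref{sup} follows. \hfill$\Box$

\medskip
{\it Remarks.} (What is not proved)
\begin{enumerate}
\item The set $E$ cannot be omitted, as the networks in \cite{Ba} show. We do not know whether it is countable. Theorem \ref{fork} does not identify any particular $t<t_2$ as a good parameter.
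\item Step 3 needs a binary tree. It does not apply to a single address with infinitely many side branches. We expect that for almost every $t$ the thin points have a bounded finite number of addresses, but we have only proved that the number is countable.
\item Our estimates concern exponential rates. They do not show that the density is positive at thick points. They also leave open the two conjectures of \cite{Ba}, that the density is bounded unless $\beta$ is a weak Perron number, and that the singular parameters are nowhere dense.
\end{enumerate}

\begin{thebibliography}{99}\small
\bibitem{Bak} S. Baker, The growth rate and dimension theory of beta-expansions, Fund. Math. 219 (2012).
\bibitem{Ba} C. Bandt, Finite orbits in multivalued maps and Bernoulli convolutions, Adv. Math. 324 (2018), arXiv:1509.08672.
\bibitem{BF} J. Barral and D.-J. Feng, On multifractal formalism for self-similar measures with overlaps, Math. Z. 298 (2021).
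\bibitem{CFMZ} G. Cheng, X. Fang, X. Ma and H. Zhang, Strict Hausdorff-dimension drop for quartic Salem Bernoulli convolutions, arXiv:2610.12072.
\bibitem{EJK} P. Erd\H os, I. Jo\'o and V. Komornik, Characterization of the unique expansions $1=\sum q^{-n_i}$ and related problems, Bull. Soc. Math. France 118 (1990).
\bibitem{FS} D.-J. Feng and N. Sidorov, Growth rate for beta-expansions, Monatsh. Math. 162 (2011).
\bibitem{Fu} H. Furstenberg, Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation, Math. Systems Theory 1 (1967).
\bibitem{GS} P. Glendinning and N. Sidorov, Unique representations of real numbers in non-integer bases, Math. Res. Lett. 8 (2001).
\bibitem{Ho} M. Hochman, On self-similar sets with overlaps and inverse theorems for entropy, Ann. of Math. 180 (2014).
\bibitem{JR} T. Jordan and A. Rapaport, Dimension of ergodic measures projected onto self-similar sets with overlaps, Proc. London Math. Soc. 122 (2021).
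\bibitem{JSS} T. Jordan, P. Shmerkin and B. Solomyak, Multifractal structure of Bernoulli convolutions, Math. Proc. Cambridge Philos. Soc. 151 (2011).
\bibitem{Ke} T. Kempton, Counting $\beta$-expansions and the absolute continuity of Bernoulli convolutions, Monatsh. Math. 171 (2013).
\bibitem{KK1} S. Kittle and C. Kogler, The exact overlaps conjecture for self-similar measures on the real line, arXiv:2610.10511.
\bibitem{KK2} S. Kittle and C. Kogler, On $L^p$ density of self-similar measures and Bernoulli convolutions, arXiv:2611.17277.
\bibitem{KKL} V. Komornik, D. Kong and W. Li, Hausdorff dimension of univoque sets and Devil's staircase, Adv. Math. 305 (2017).
\bibitem{MS} R. D. Mauldin and K. Simon, The equivalence of some Bernoulli convolutions to Lebesgue measure, Proc. Amer. Math. Soc. 126 (1998).
\bibitem{MY} C. G. Moreira and J.-C. Yoccoz, Stable intersections of regular Cantor sets with large Hausdorff dimensions, Ann. of Math. 154 (2001).
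\bibitem{OA1} OpenAI, The entropy-rate dimension formula for self-similar measures on the line, preprint (2026), github.com/openai/math.
\bibitem{OA2} OpenAI, Arithmetic classification and non-Pisot singularity for Bernoulli convolutions, preprint (2026), github.com/openai/math.
\bibitem{PSS} Y. Peres, W. Schlag and B. Solomyak, Sixty years of Bernoulli convolutions, in: Fractal Geometry and Stochastics II, Birkh\"auser 2000.
\bibitem{PS} Y. Peres and B. Solomyak, Absolute continuity of Bernoulli convolutions, a simple proof, Math. Res. Lett. 3 (1996).
\bibitem{Sh14} P. Shmerkin, On the exceptional set for absolute continuity of Bernoulli convolutions, Geom. Funct. Anal. 24 (2014).
\bibitem{Sh19} P. Shmerkin, On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions, Ann. of Math. 189 (2019).
\bibitem{Si3} N. Sidorov, Almost every number has a continuum of $\beta$-expansions, Amer. Math. Monthly 110 (2003).
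\bibitem{Si9} N. Sidorov, Expansions in non-integer bases: lower, middle and top orders, J. Number Theory 129 (2009).
\bibitem{So} B. Solomyak, On the random series $\sum\pm\lambda^n$ (an Erd\H os problem), Ann. of Math. 142 (1995).
\bibitem{Ta} T. Tao, The logarithmically averaged Chowla and Elliott conjectures for two-point correlations, Forum Math. Pi 4 (2016).
\end{thebibliography}

\end{document}
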